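\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsfonts}
\usepackage{fullpage}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ai}{\ensuremath{A_\infty}}
\newcommand{\Mo}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zp}{\mathbb{Z}_{(p)}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\U}{\mathcal{U}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\St}{\mathrm{St}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}
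\title{Cusp forms and the classes on the moduli space of curves produced by Gromov-Witten theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
In this paper we study whether a two-dimensional field theory can produce non-tautological classes on the moduli space of curves. The first candidates are the classes in genus one which come from cusp forms. We prove that, for every smooth projective variety, every genus one Gromov-Witten class of positive degree restricts to zero on the open moduli space. In particular, the holomorphic form attached to a cusp form is never a Gromov-Witten class. It follows that all Gromov-Witten classes of degree eleven vanish, in every genus, and that Gromov-Witten classes do not generate the algebraic cohomology of the moduli space. The proof compares a curve with its cyclic covers of degree $p$, modulo $p$.
\end{abstract}
\maketitle

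\section{Introduction} \label{sec_intro}

In this paper we ask which classes on the moduli space of curves can be produced by a two-dimensional field theory. Kontsevich \cite{kont} attached classes on the open moduli space to any cyclic $\ai$-algebra, and Hamilton \cite{ham} showed that a solution of the quantum master equation lifts them to a compactification. One hopes to find new classes in this way, but the examples in these papers yield polynomials in the kappa classes on the open moduli space \cite{igusa}, \cite{mondello}; see also \cite[\S 5]{morita}. The basic question is whether such a construction ever leaves the tautological ring.

These algebraic constructions are models of Gromov-Witten theory. According to Costello \cite{costello}, the construction applied to the Fukaya category of a manifold should recover the restriction of its Gromov-Witten classes to the open moduli space; see \cite{hh} for recent work on this comparison. For Gromov-Witten theory itself the question is the subject of a conjecture of Levine and Pandharipande \cite{lp}, which predicts that the Gromov-Witten classes of a smooth projective variety are tautological in cohomology. This is known for targets with semisimple quantum cohomology \cite{teleman}, for curves \cite{janda}, for complete intersections \cite{abpz} and, more generally, for targets which degenerate into elementary pieces \cite{mr}. Each of these results uses special properties of the target. The conjecture does not follow from the axioms: Pandharipande and Zvonkine \cite{pz} constructed a cohomological field theory which takes as a value the class in $H^{11}(\Mb_{1,11})$ of the discriminant cusp form.

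Genus one is the first test. There the tautological classes of positive degree vanish on the open moduli space $\Mo_{1,n}$, and the nonzero classes of positive degree on $\Mo_{1,n}$ which lift to the Deligne-Mumford compactification all come from cusp forms. Our main result, Theorem \ref{thm_main}, says that Gromov-Witten theory produces none of them:
\begin{quote}
\emph{For every smooth complex projective variety, and for arbitrary insertions, every genus one Gromov-Witten class of positive degree restricts to zero on $\Mo_{1,n}$.}
\end{quote}
Hence the example of Pandharipande and Zvonkine has no geometric counterpart. We deduce that Gromov-Witten classes of degree eleven vanish in every genus, and that the bielliptic classes of \cite{gpnon} and \cite{vz} on $\Mb_{2,20}$ and $\Mb_{12}$ are not polynomials in Gromov-Witten classes. We also obtain the conjecture of Levine and Pandharipande in genus one when there are at most eleven marked points, and when the target has dimension at most ten.

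The proof has two parts. Galois theory shows that an algebraic correspondence from a power of a variety $X$ can only produce cusp forms of weight at most $\dim X+1$. On the other hand, we show that if a Gromov-Witten class of $X$ were nonzero on $\Mo_{1,n}$ in odd degree, then for almost every prime $p$ the deformations of the $p$-fold covers of the stable maps would give a correspondence producing a cusp form of weight at least $p-n$. The use of a cyclic symmetry of the source curve goes back, in genus zero, to the quantum Steenrod operations \cite{fukaya}, \cite{seidel}. Gu\'er\'e \cite{guere} obtained congruences in quantum $K$-theory from virtual localisation for finite groups acting on the target. Our localisation formula is an adaptation of those in \cite{gploc} and \cite{ckl}. The principle that level $p$ can be exchanged for a higher weight modulo $p$ is familiar from the theory of modular forms \cite{as}.

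We do not prove the whole conjecture in genus one. The first group that we leave undecided is $H^{13}(\Mb_{1,12})$, for targets of dimension at least eleven. Nor do we settle the question for arbitrary $\ai$-algebras, since the bound on the weight uses the algebraic geometry of the target.

The sections are arranged as follows. Section \ref{sec_genusone} describes the classes in genus one and proves the bound on the weight. Section \ref{sec_covers} is topological: it introduces the $p$th power of a class and shows that taking a $p$th power raises the weight. Section \ref{sec_loc} proves a virtual localisation formula modulo $p$, which is used in Section \ref{sec_powers} to construct $p$th powers of Gromov-Witten classes and to prove the main theorem. Section \ref{sec_apps} contains the applications.

\subsection*{Notation and conventions}

Our stacks are separated Deligne-Mumford stacks of finite type which are global quotients. Until Theorem \ref{thm_main}, varieties, stacks and cycles are defined over $\overline{\Q}\subset\mathbb{C}$. Cohomology is singular cohomology unless stated otherwise.

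We write $p$ for a prime with $p\geq 5$, $G$ for the group of $p$th roots of unity, $\sigma$ for a generator of $G$, and $u\in H^2(BG)$ for the first Chern class of the standard character. A stack is \emph{$p$-tame} if all its stabilisers have order prime to $p$. With coefficients in $\Zp$ or $\Fp$, such a stack has the same cohomology and Borel-Moore homology as its coarse space, and it satisfies Poincar\'e duality if it is smooth.

We put $V:=\Z^2$, $E:=V_{\mathbb{R}}/V$ and $\Gamma:=SL(V)$, and we identify the $p$-torsion of $E$ with $V/p$. The principal congruence subgroups are denoted by $\Gamma(p^m)$. A class in the first cohomology of $\Gamma$ is \emph{parabolic} if it restricts to zero on the subgroup generated by $t:=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. We denote by $P_j(R)$ the $\Gamma$-module of homogeneous polynomials of degree $j$ on $V$ with coefficients in a ring $R$.

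\section{Classes in genus one} \label{sec_genusone}

In this section we express the odd classes on $\Mo_{1,n}$ that concern us in terms of the cohomology of $\Gamma$. We then bound the weights of the cusp forms that can be reached from a fixed variety.

\subsection{Symbols}

Let $Y_n$ be the moduli stack of smooth genus one curves with marked points $x_1,\ldots,x_n$ which are allowed to coincide. It contains $\Mo_{1,n}$ as an open substack. Taking Jacobians fibres $Y_n$ over $\Mo_{1,1}\simeq B\Gamma$, with fibre $E^n/E=E^{n-1}$ and fibre coordinates $y_i:=x_i-x_1$.

Let $R$ be a ring in which $6$ is invertible. Over $R$, the group $\Gamma$ has cohomological dimension one. It has no invariants in the odd cohomology of $E^{n-1}$, because it contains $-1$. Hence for odd $k$ we have
\begin{equation} \label{eqn_leray}
H^k(Y_n;R)=H^1\big(\Gamma;H^{k-1}(E^{n-1};R)\big).
\end{equation}

\begin{defi}
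Let $k$ be odd and put $j:=k-1$.
\begin{enumerate}
\item The \emph{symbol} of $a\in H^k(Y_k;R)$ is its image in $H^1(\Gamma;P_j(R))$ under the natural projections
\[ H^j(E^j;R)\to H^1(E;R)^{\otimes j}\to P_j(R). \]
\item The $\Gamma$-module $H^j(E^{n-1};\Q)$ is a direct sum of copies of the irreducible modules $P_i(\Q)$. Let $H_{\leq h}$ be the sum of those with $i\leq h$. A class in $H^k(Y_n;\Q)$ has \emph{height at most $h$} if it lies in $H^1(\Gamma;H_{\leq h})$.
\end{enumerate}
\end{defi}

For a subset $S\subset\{2,\ldots,n\}$ with $k-1$ elements, let $Y_S\subset Y_n$ be the substack where $x_i=x_1$ for all $i\notin S$. It is a copy of $Y_k$.

\begin{lemma} \label{lem_detect}
Let $k$ be odd and $a\in H^k(Y_n;\Q)$. If the symbol of $a|_{Y_S}$ vanishes for every $S$ with $k-1$ elements, then $a$ restricts to zero on $\Mo_{1,n}$.
\end{lemma}

\begin{proof}
The fibre of $\Mo_{1,n}$ over $\Mo_{1,1}$ is the open set $C\subset E^{n-1}$ where the $y_i$ are distinct and nonzero. Restriction to $C$ kills $H^2(E)$ in each factor. It also kills the classes of the diagonals, and hence the summand $\Lambda^2H^1(E)\subset H^1(E)\otimes H^1(E)$ in each pair of factors. Therefore the restriction map on $H^{k-1}(E^{n-1};\Q)$ factors through $\bigoplus_S P_{k-1}(\Q)$. The lemma follows from \eqref{eqn_leray} and the naturality of the Leray spectral sequence.
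\end{proof}

\subsection{Gromov-Witten classes}

Let $X$ be a smooth projective variety, $\beta\in H_2(X;\Z)$, and $\gamma\in H^\bullet(X^n;\Q)$ a homogeneous class. The \emph{Gromov-Witten class}
\[ \Omega_{g,n,\beta}(\gamma)\in H^\bullet(\Mb_{g,n};\Q) \]
is Poincar\'e dual to the pushforward of $\ev^*\gamma\cap[\Mb_{g,n}(X,\beta)]^{\vir}$; see \cite{behrend}.

Let $M_n(\beta)\subset\Mb_{1,n}(X,\beta)$ be the open substack where the source curve has a smooth component of genus one. The rest of such a curve consists of rational tails, and contracting them defines a proper map $\rho:M_n(\beta)\to Y_n$. Put
\begin{equation} \label{eqn_class}
a_\beta(\gamma):=\rho_*\big(\ev^*\gamma\cap[M_n(\beta)]^{\vir}\big)\in H^k(Y_n;\Q).
\end{equation}
The virtual dimension $\delta$ and the degree $k$ are given by
\begin{equation} \label{eqn_degree}
\delta=n+\int_\beta c_1(X),\qquad k=\deg\gamma+2n-2\delta.
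\end{equation}
The preimage of $\Mo_{1,n}$ is the same whether we regard it as a substack of $\Mb_{1,n}$ or of $Y_n$. Hence $\Omega_{1,n,\beta}(\gamma)$ and $a_\beta(\gamma)$ have the same restriction to $\Mo_{1,n}$.

\subsection{A bound on the weight}

Fix a prime $\ell$. We use the following facts about the two-dimensional $\ell$-adic Galois representation $r_f$ attached to a cuspidal eigenform $f$ of level one and weight $i+2$.
\begin{enumerate}
\item Regard $P_i(\overline{\Q}_\ell)$ as the $i$th symmetric power of the first cohomology of the universal elliptic curve. The parabolic part of $H^1(\Gamma;P_i(\overline{\Q}_\ell))$ is the direct sum of the $r_f$ and is pure of weight $i+1$. The quotient by the parabolic part is zero or $\overline{\Q}_\ell(-i-1)$ \cite{deligne}, \cite{cf}.
\item The Zariski closure of the image under $r_f$ of any open subgroup of the Galois group contains $SL_2$ \cite{ribet}.
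\item The two Hodge-Tate weights of $r_f$ differ by $i+1$ \cite{falmod}.
\end{enumerate}

\begin{lemma} \label{lem_galois}
Let $X$ be a smooth projective variety of dimension $d$ over a number field $K$, and let $H$ be its total $\ell$-adic cohomology over $\overline{\Q}$. Suppose that a Tate twist of $r_f$ is a subquotient of the $\Gal(\overline{\Q}/K)$-module $H^{\otimes m}$ for some $m$. Then $f$ has weight at most $d+1$.
\end{lemma}

\begin{proof}
Let $\mathbf{G}$ be the Zariski closure of the image of the Galois group in $GL(H)$. Every Galois subquotient of $H^{\otimes m}$ is a representation of $\mathbf{G}$. So $r_f$ gives a homomorphism $\mathbf{G}\to PGL_2$, which is surjective by (2). Passing to Lie algebras, the trace zero adjoint representation $\ad^0 r_f$ is a quotient of $\mathrm{Lie}(\mathbf{G})\subset\End(H)$.

The representation $H$ is Hodge-Tate with weights in an interval of length $d$ \cite{falhodge}, so the weights of $\End(H)$ lie in $[-d,d]$. If $f$ has weight $i+2$, then $i+1$ is a Hodge-Tate weight of $\ad^0 r_f$ by (3). Hence $i+1\leq d$.
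\end{proof}

\begin{prop} \label{prop_bound}
Let $X$ be a smooth projective variety of dimension $d$, let $Z$ be an algebraic cycle on $Y_N\times X^m$ with rational coefficients, and let $\gamma\in H^\bullet(X^m;\Q)$. If the class $Z(\gamma)\in H^k(Y_N;\Q)$ has odd degree, then it is parabolic and has height at most $d$.
\end{prop}

\begin{proof}
Choose a number field over which $X$ and $Z$ are defined. Then $Z$ induces a Galois equivariant map into $H^k(Y_N;\overline{\Q}_\ell)$ from a Tate twist of $H^{\deg\gamma}(X^m;\overline{\Q}_\ell)$ which is pure of weight $k$. By \eqref{eqn_leray}, the target is a direct sum of copies of the modules
\[ H^1(\Gamma;P_i(\overline{\Q}_\ell))\big(-\tfrac{k-1-i}{2}\big). \]
The non-parabolic quotient of this module has weight $k+i+1>k$, so the image of $Z$ is parabolic. If the image has a nonzero component in this module, then Lemma \ref{lem_galois} applies to an eigenform of weight $i+2$, and so $i<d$.
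\end{proof}

It is essential for what follows that this bound does not depend on $N$ or $m$.

\section{Cyclic covers} \label{sec_covers}

In this section we define the $p$th power of a class on $Y_n$. We show that if a class has a nonzero parabolic symbol modulo $p$, then every $p$th power of it has large height. The section makes no use of Gromov-Witten theory.

Label the markings of $Y_{pn}$ as $x_{i,b}$, where $1\leq i\leq n$ and $b\in\Z/p$, and let $\sigma$ act by shifting $b$. This action preserves the fibres over $\Mo_{1,1}$. Its fixed locus consists of the curves with
\[ x_{i,b+1}=x_{i,b}+v\quad\text{for all $i$ and $b$}, \]
where $v$ is a $p$-torsion point of the Jacobian. Let $F$ be the part of the fixed locus where $v\neq 0$. Dividing the curve by the translation by $v$ defines a finite \'etale map
\[ q:F\to Y_n. \]

\begin{defi} \label{def_power}
A \emph{$p$th power} of $a\in H^k(Y_n;\Zp)$ is a class $\tilde a\in H^{pk}_G(Y_{pn};\Zp)$ with the following property. The component of $\tilde a|_F$ in $H^k(F;\Fp)\otimes H^{(p-1)k}(BG;\Fp)$ is
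\[ \epsilon\, q^*a\otimes u^{(p-1)k/2} \]
for some $\epsilon\in\Fp^\times$. If $k$ is odd, the height of $\tilde a$ means the height of its image in $H^{pk}(Y_{pn};\Q)$.
\end{defi}

For the rest of this section $n=k$ is odd and $j:=k-1\geq 2$. The fibre of $Y_{pk}$ is the torus
\[ T:=E^{pk}/E=T_0\times(E^p)^j,\qquad T_0:=E^p/E, \]
with the $x_{1,b}$ as homogeneous coordinates on $T_0$ and $y_{i,b}:=x_{i,b}-x_{1,b}$ as coordinates on the other factors. The actions of $G$ and $\Gamma$ on $T$ commute and respect this decomposition. The fixed set is
\[ T^G=(V/p)\times E^j, \]
with coordinates $(v,y_2,\ldots,y_k)$.

Let $s_1$ act by $-1$ on $T_0$, and for $2\leq i\leq k$ let $s_i$ act by $-1$ on the coordinates $y_{i,b}$. These involutions commute with $G$ and $\Gamma$, so they act on $Y_{pk}$. Put
\[ \Pi:=\frac{1+s_1}{2}\prod_{i=2}^k\frac{1-s_i}{2}. \]

\begin{lemma} \label{lem_fibre}
The projector $\Pi$ annihilates $H^{pk}_G(T;\Zp)$.
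\end{lemma}

\begin{proof}
We use the spectral sequence whose terms are
\[ H^s\big(G;H^m(T_0)\otimes B\big),\qquad B:=H^{m'}\big((E^p)^j\big),\qquad s+m+m'=pk. \]
On the image of $\Pi$, the degree $m$ is even and $m'$ is a sum of $j$ odd numbers. Hence $s$ is odd.

Let $I$ be the augmentation ideal of $\Zp[G]$. Then $H^\bullet(T_0)=\Lambda^\bullet I\otimes\Lambda^\bullet I$. For $0<i<p$ there is an exact sequence
\[ 0\to\Lambda^iI\to\Lambda^i\big(\Zp[G]\big)\to\Lambda^{i-1}I\to 0 \]
whose middle term is a free $G$-module. By dimension shifting, the Tate cohomology group $\widehat{H}^s(G;H^m(T_0)\otimes B)$ is a sum of copies of $\widehat{H}^{s-m}(G;B)$. By the K\"unneth theorem, $B$ is a sum of trivial and free $G$-modules, so its Tate cohomology vanishes in odd degrees. As $s-m$ is odd and $s>0$, all the relevant terms vanish.
\end{proof}

Let $W:=H^1(E;\Fp)^{\otimes j}$ be the space of $j$-linear forms on $V/p$. For $\alpha\in H^{pk-1}_G(T;\Zp)$ and $v\in V/p$, define
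\[ f_\alpha(v)\in W \]
to be the coefficient of $u^{(p-1)k/2}$ in the component of $\alpha|_{\{v\}\times E^j}$ lying in $W\otimes H^{(p-1)k}(BG;\Fp)$. The degrees match because $j+(p-1)k=pk-1$.

\begin{lemma} \label{lem_lines}
If $\alpha$ maps to zero in $H^{pk-1}(T;\Zp)$, then $\sum_{v\in\lambda}f_\alpha(v)=0$ for every line $\lambda\subset V/p$.
\end{lemma}

\begin{proof}
Choose $w_1\in V$ spanning $\lambda$ modulo $p$, and arbitrary $w_2,\ldots,w_k\in V$. Each $w_i$ defines a homomorphism $S^1\to E$. Together these give a $G$-equivariant map to $T$ from the torus
\[ N:=\big((S^1)^p/S^1\big)\times\big((S^1)^p\big)^j, \]
which has dimension $pk-1$. By hypothesis $\int_N\alpha=0$.

The fixed set of $N$ consists of $p$ copies of $(S^1)^j$, one mapping to $\{v\}\times E^j$ for each $v\in\lambda$. The normal bundle of each copy is the constant bundle on the sum of $k$ reduced regular real representations. Its Euler class is a unit multiple of $u^{(p-1)k/2}$. The unit is the same for every copy, since the copies are translates of one another. The localisation formula modulo $p$ \cite[\S 5.3]{ap} therefore shows that $\int_N\alpha$ is congruent to a unit multiple of $\sum_{v\in\lambda}f_\alpha(v)(w_2,\ldots,w_k)$.
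\end{proof}

\begin{lemma} \label{lem_congruence}
A parabolic class in $H^1(\Gamma;P_j(\Fp))$ which restricts to zero on some $\Gamma(p^m)$ is zero.
\end{lemma}

\begin{proof}
We may assume that $m\geq 2$. Choose a representing cocycle $c$ with $c(t)=0$. The group $\Gamma(p)$ acts trivially on the coefficients, so $c$ restricts to a $\Gamma$-equivariant homomorphism on $\Gamma(p)$. This homomorphism kills $t^p$ and $\Gamma(p^m)$. The Frattini quotient of the $p$-group $\Gamma(p)/\Gamma(p^m)$ is the irreducible module $\mathfrak{sl}_2(\Fp)$, so this group is generated by the conjugates of $t^p$. Hence $c$ vanishes on $\Gamma(p)$ and descends to $SL_2(\Fp)$. There it vanishes on the Sylow $p$-subgroup generated by $t$, so it is a coboundary.
\end{proof}

\begin{theorem} \label{thm_raise}
Let $k\geq 3$ be odd, $h\geq 0$ and $p>h+k$. Suppose that $a\in H^k(Y_k;\Zp)$ has a $p$th power of height at most $h$. If the symbol of $a$ in $H^1(\Gamma;P_{k-1}(\Fp))$ is parabolic, then it is zero.
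\end{theorem}

\begin{proof}
Let $\tilde a$ be the $p$th power. On $F$ the involution $s_1$ sends $v$ to $-v$ and fixes the $y_i$, so $q\circ s_1=q$. The other $s_i$ commute with $q$. We may therefore replace $\tilde a$ by $\Pi\tilde a$, and $a$ by its component in $H^1(\Gamma;H^1(E)^{\otimes j})$, without changing the hypotheses or the symbol. By Lemma \ref{lem_fibre} and the Leray spectral sequence over $B\Gamma$, we then have
\[ \tilde a\in H^1\big(\Gamma;H^{pk-1}_G(T;\Zp)\big). \]

Let $\St$ be the space of $\Fp$-valued functions on the set of lines in $V/p$, modulo the constants. This is the Steinberg module, which is irreducible of dimension $p$. Define a $\Gamma$-equivariant map
\[ \Theta:H^{pk-1}_G(T;\Zp)\to\St\otimes W,\qquad\Theta(\alpha)(\lambda):=\sum_{v\in\lambda}f_\alpha(v). \]
We will compute the restriction of $\Theta_*\tilde a$ to a congruence subgroup in two ways.

First we use the bound on the height. Let $L$ be the image of $H^{pk-1}_G(T;\Zp)$ in the torsion free module $H^{pk-1}(T;\Zp)$, and put $L_0:=L\cap H_{\leq h}$. By Lemma \ref{lem_lines}, the map $\Theta$ factors through $L$. Its restriction to $L_0$ is adjoint to an equivariant map $L_0\otimes V^{\otimes j}\to\St$. The source of this map is a lattice in a sum of modules $P_i(\Q)$ with $i\leq h+j$, so it has an invariant filtration whose quotients are free of rank at most $h+k<p$. Its reduction modulo $p$ therefore has no composition factor of dimension $p$. Hence $\Theta(L_0)=0$, and $\Theta$ factors through the torsion free module $L/L_0$.

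Since $\tilde a$ has height at most $h$, its image in $H^1(\Gamma;L/L_0)$ is torsion. It is therefore represented by a cocycle $g\mapsto p^{-r}(gz-z)$ with $z\in L/L_0$. As $\Gamma$ acts on $L/L_0$ through an algebraic representation, $\Gamma(p^m)$ acts trivially modulo $p^{r+1}$ when $m$ is large. On this subgroup the cocycle is divisible by $p$, so
\begin{equation} \label{eqn_dies}
\Theta_*\tilde a\ \text{ restricts to zero on }\Gamma(p^m).
\end{equation}

Next we use Definition \ref{def_power}. The group $\Gamma(p)$ acts trivially on $V/p$ and on $W$. So applying $\alpha\mapsto f_\alpha(v)$ to $\tilde a$ gives a homomorphism $\phi_v:\Gamma(p)\to W$ for each $v\in V/p$. Suppose that $v$ spans a line $\lambda$, and let $w\in V$ lift $v$. The quotient of $E$ by $v$ has lattice $V':=V+\Z\frac{w}{p}$, and $\Gamma(p)$ is contained in $\Gamma':=SL(V')$. Represent $a$ modulo $p$ by a cocycle $A$ on $\Gamma'$ with values in the $j$-linear forms on $V'/p$. Definition \ref{def_power} says that
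\begin{equation} \label{eqn_phi}
\phi_v(g)(w_2,\ldots,w_k)=\epsilon\,A(g)(w_2,\ldots,w_k)\qquad\text{for }g\in\Gamma(p),\ w_i\in V\subset V'.
\end{equation}
Thus $\phi_v$ depends only on $\lambda$, and we denote it by $\phi_\lambda$. The kernel of $V/p\to V'/p$ is $\lambda$, so $\phi_\lambda$ takes values in the one-dimensional space $(\lambda^\perp)^{\otimes j}\subset W$.

The restriction of $\Theta_*\tilde a$ to $\Gamma(p)$ sends $g$ to the function $\lambda\mapsto\phi_0(g)-\phi_\lambda(g)$. By \eqref{eqn_dies}, this function is constant when $g\in\Gamma(p^m)$. The spaces $(\lambda^\perp)^{\otimes j}$ for distinct lines $\lambda$ intersect in zero. It follows that every $\phi_\lambda$ vanishes on $\Gamma(p^m)$.

Now fix $\lambda$, and note that $\Gamma'(p^{m+1})\subset\Gamma(p^m)$. By \eqref{eqn_phi}, there is a nonzero $e\in V'/p$ such that $A(g)(e,\ldots,e)=0$ for all $g\in\Gamma'(p^{m+1})$. The restriction of $A$ to this normal subgroup is $\Gamma'$-equivariant, and $\Gamma'$ acts transitively on the nonzero vectors of $V'/p$. So the same equation holds for every $e$. As $j<p$, the polynomial attached to $A(g)$ is zero. Hence the symbol of $a$ modulo $p$ restricts to zero on $\Gamma'(p^{m+1})$, and Lemma \ref{lem_congruence} completes the proof.
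\end{proof}

\section{Localisation modulo $p$} \label{sec_loc}

In this section we adapt the virtual localisation formula to the finite group $G$. Rational coefficients would lose all the information, so we write $A_\bullet$ for the integral Chow groups of \cite{eg}, \cite{kresch}, tensored with $\Zp$. Virtual classes and virtual pullbacks are constructed from deformation to the normal cone and homotopy invariance, both of which hold for these groups \cite{kresch}. If $G$ acts on $\X$, we put $A^G_\bullet(\X):=A_\bullet([\X/G])$.

\begin{lemma} \label{lem_tame} \
\begin{enumerate}
\item If $\X$ is $p$-tame, then $A_\bullet(\X)$ is spanned by the classes of integral closed substacks.
\item If $G$ acts on $\X$ and $[\X/G]$ is $p$-tame, then $A^G_\bullet(\X)[u^{-1}]=0$.
\item Let $f:\X'\to\X$ be finite and representable. If the number of points in every geometric fibre is prime to $p$, then $f_*$ is surjective on $A_\bullet$.
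\end{enumerate}
\end{lemma}

\begin{proof}
By excision and noetherian induction, it suffices to prove (1) and (3) after passing to reduced stacks and replacing $\X$ by a nonempty open substack. In (3) we may then assume that $f$ is \'etale, in which case $f_*f^*$ is multiplication by a unit.

In (1) we may assume that $\X$ is a gerbe over an integral scheme. The fundamental group of its generic fibre is an extension of an absolute Galois group by a finite group $H$ of order prime to $p$. A Sylow $p$-subgroup meets $H$ trivially, so it is contained in an open subgroup which meets $H$ trivially. After shrinking $\X$, this subgroup gives a finite \'etale cover of $\X$ by a scheme, of degree prime to $p$. Now (1) follows from (3).

By (1), the Chow groups of a $p$-tame stack vanish in negative dimensions. This gives (2).
\end{proof}

Let $G$ act on a $p$-tame stack $\U$ with an equivariant perfect obstruction theory. The fixed stack $\U^G$ parameterises pairs $(x,\tau)$, where $x$ is a point of $\U$ and $\tau$ is an element of order $p$ lying over $\sigma$ in the stabiliser of $x$ in $[\U/G]$. Let $\iota:\U^G\to\U$ be the map which forgets $\tau$. As in \cite{gploc}, the obstruction theory splits over $\U^G$ into a fixed part, which defines $[\U^G]^{\vir}$, and a moving part, whose dual is the virtual normal bundle $N^{\vir}$.

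Assume that $N^{\vir}$ is a complex $[N_0\to N_1]$ of vector bundles with no trivial weights. The equivariant Euler class of $N_i$ is a unit multiple of a power of $u$ plus nilpotent terms. Hence $e(N^{\vir}):=e(N_0)/e(N_1)$ is defined and invertible once $u$ is inverted.

\begin{prop} \label{prop_loc}
In $A^G_\bullet(\U)[u^{-1}]$ we have
\[ [\U]^{\vir}=\iota_*\frac{[\U^G]^{\vir}}{e(N^{\vir})}. \]
\end{prop}

\begin{proof}
We follow the proof for a torus in \cite[\S 3]{ckl}. The new point is that $\iota$ is finite and unramified, but need not be an embedding.

The stabilisers of $[\U/G]$ have order not divisible by $p^2$. A nonempty fibre of $\iota$ is therefore in bijection with the Sylow $p$-subgroups of a stabiliser, so its cardinality is $1$ modulo $p$. Away from the image of $\iota$, the stack $[\U/G]$ is $p$-tame. By excision and Lemma \ref{lem_tame}, we can write $[\U]^{\vir}=\iota_*\alpha$ with $\alpha\in A^G_\bullet(\U^G)[u^{-1}]$.

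The obstruction theory embeds the normal cone of $\iota$ in $N_0$, and so defines a virtual pullback $\iota^!$ \cite{manolache}. Add $N_1$ to the obstructions of $\U^G$, with the zero map to the cotangent complex. The resulting obstruction theory has virtual class $e(N_1)\cap[\U^G]^{\vir}$, and it forms a compatible triple with those of $\U$ and $\iota$. The functoriality of virtual pullbacks \cite[Corollary 4.9]{manolache} gives
\[ \iota^![\U]^{\vir}=e(N_1)\cap[\U^G]^{\vir}. \]

We compute $\iota^!\iota_*\alpha$ by base change. The stack $\U^G\times_\U\U^G$ is the disjoint union of the diagonal and the stack $\mathcal{R}$ of triples $(x,\tau,\tau')$ with $\tau\neq\tau'$. The diagonal contributes $e(N_0)\cap\alpha$. An element of order $p$ which commutes with $\tau$ is a power of $\tau$, so no such element commutes with both $\tau$ and $\tau'$. Hence $[\mathcal{R}/G]$ is $p$-tame, and $\mathcal{R}$ contributes nothing by Lemma \ref{lem_tame}. We conclude that $e(N_0)\cap\alpha=e(N_1)\cap[\U^G]^{\vir}$.
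\end{proof}

\section{Powers of Gromov-Witten classes} \label{sec_powers}

In this section we construct $p$th powers of the classes \eqref{eqn_class} and prove the main theorem. The natural candidate is the Gromov-Witten class with curve class $p\beta$ and $pn$ markings, but its virtual class may have $p$ in its denominators. We avoid this by keeping the virtual class only near the locus of cyclic covers and then taking closures. The result is still an algebraic cycle, which is all that Proposition \ref{prop_bound} requires.

\begin{theorem} \label{thm_power}
Let $X$ be a smooth projective variety and $\gamma\in H^\bullet(X^n;\Z)$ a homogeneous class. Suppose that $M_n(\beta)$ is $p$-tame and that $H_2(X;\Z)$ has no $p$-torsion. Then \eqref{eqn_class} defines a class $a\in H^k(Y_n;\Zp)$, and $a$ has a $p$th power $\tilde a$ whose image in $H^{pk}(Y_{pn};\Q)$ is $Z(\gamma^{\times p})$ for some algebraic cycle $Z$ on $Y_{pn}\times X^{pn}$.
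\end{theorem}

\begin{proof}
Write $M:=M_n(\beta)$ and $\widetilde{M}:=M_{pn}(p\beta)$. The class $a$ is defined over $\Zp$ because $M$ and $Y_n$ are $p$-tame. The group $G$ acts on $\widetilde{M}$ by relabelling the markings, and the maps $\tilde\rho:\widetilde{M}\to Y_{pn}$ and $\ev:\widetilde{M}\to X^{pn}$ are equivariant. Let $Y^\circ\subset Y_{pn}$ be the complement of the component $v=0$ of the fixed locus, and put $\widetilde{M}^\circ:=\tilde\rho^{-1}(Y^\circ)$. Let $\U\subset\widetilde{M}^\circ$ be the invariant open substack of points whose stabiliser has order prime to $p$.

We begin by identifying the fixed points. Suppose that a stable map $\tilde f:\widetilde{C}\to X$ defines a fixed point of the coarse space of $\widetilde{M}^\circ$. Then it has an automorphism which shifts the markings, and we may take this automorphism to have order a power of $p$. On the genus one component it is the translation by $v\neq 0$, so it permutes the rational tails in orbits of size $p$. Choosing one tail in each orbit and transporting it to the others, we may arrange that the automorphism has order $p$. It then acts freely, and so
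\[ \tilde f=f\circ\pi, \]
where $\pi:\widetilde{C}\to C$ is an \'etale $G$-cover and $f$ is a stable map with $n$ markings. The class of $f$ is $\beta$, as $H_2(X;\Z)$ has no $p$-torsion.

An automorphism of $\tilde f$ of order dividing $p$ which preserves the markings fixes a point of the genus one component, so it is trivial on that component. On each tail it gives an automorphism of $f$, which is trivial because $M$ is $p$-tame. Hence $\tilde f$ lies in $\U$. The same description applies in families, since an \'etale cover of $C$ is pulled back from the genus one component. It gives
\[ \U^G=M\times_{Y_n}F, \]
where the fibre product is taken along $q$.

The virtual tangent complex at $\tilde f$ is the cone of
\[ R\mathrm{Hom}\big(\Omega_{\widetilde{C}}(\widetilde{D}),\mathcal{O}_{\widetilde{C}}\big)\to R\Gamma\big(\widetilde{C},\tilde f^*T_X\big), \]
where $\widetilde{D}$ is the divisor of markings. All the sheaves here are pulled back from $C$. Moreover, $\pi_*\mathcal{O}_{\widetilde{C}}$ is a sum of torsion line bundles $L_\chi$, one for each character $\chi$ of $G$. The part of weight $\chi$ is therefore the corresponding complex for $f$, twisted by $L_\chi$. It follows that $[\U^G]^{\vir}$ is the \'etale pullback of $[M]^{\vir}$. By Riemann-Roch, each nontrivial character occurs in $N^{\vir}$ with rank $\delta$. Since $\U^G$ is finite over $M$, it has enough vector bundles, so $N^{\vir}$ has the resolution needed for Proposition \ref{prop_loc}.

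Next we construct $\tilde a$. In any fixed degree, the equivariant Chow groups and Borel-Moore homology of $\U$ are computed by the $p$-tame stack
\[ \big(\U\times(\mathbb{A}^m\setminus 0)\big)/G \]
for large $m$ \cite{eg}. By Lemma \ref{lem_tame}, the equivariant virtual class is a $\Zp$-linear combination of integral substacks of this stack. Pass to coarse spaces, which only involves dividing by integers prime to $p$, and take closures in the corresponding space for $\widetilde{M}$. We obtain an equivariant algebraic cycle $\zeta$ on the coarse space of $\widetilde{M}$, with coefficients in $\Zp$. It has dimension $p\delta$, and its homology class restricts to $[\U]^{\vir}$.

Let $P(\gamma)\in H_G^{p\deg\gamma}(X^{pn};\Z)$ be the external Steenrod power of $\gamma$ \cite[Chapter VII]{se}. Its underlying nonequivariant class is $\gamma^{\times p}$. Modulo $p$, its restriction to the diagonal $X^n$ is a unit multiple of $\gamma\,u^{(p-1)\deg\gamma/2}$, plus terms of higher degree on $X^n$. Put
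\[ \tilde a:=\tilde\rho_*\big(\ev^*P(\gamma)\cap\zeta\big). \]
By \eqref{eqn_degree}, this class lies in $H^{pk}_G(Y_{pn};\Zp)$. Its underlying rational class is $Z(\gamma^{\times p})$, where $Z$ is the pushforward to $Y_{pn}\times X^{pn}$ of the nonequivariant cycle underlying $\zeta$.

It remains to compute $\tilde a|_F$. We have seen that $G$ acts freely on the complement of $\U$ in the coarse space of $\widetilde{M}^\circ$. So restriction from $\widetilde{M}^\circ$ to $\U$ is an isomorphism on the equivariant Borel-Moore homology of the coarse spaces once $u$ is inverted. Hence the formula of Proposition \ref{prop_loc} holds for the class of $\zeta$ over the whole of $Y^\circ$. Let $\rho':\U^G\to F$ be the projection and let $N_F$ be the normal bundle of $F$ in $Y^\circ$. Pushing forward to $Y^\circ$ and restricting to $F$, we find
\begin{equation} \label{eqn_restrict}
\tilde a|_F=e(N_F)\cdot\rho'_*\left(\frac{\ev^*P(\gamma)\cap[\U^G]^{\vir}}{e(N^{\vir})}\right)
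\end{equation}
in $H^\bullet(F;\Fp)\otimes H^\bullet(BG;\Fp)[u^{-1}]$. No information is lost here, because $u$ is not a zero divisor in $H^\bullet(BG;\Fp)$.

Each nontrivial character occurs in $N_F$ with rank $n$. So the terms of $e(N_F)$ and $e(N^{\vir})$ which have degree zero on $F$ and on $\U^G$ are constant unit multiples of $u^{(p-1)n}$ and $u^{(p-1)\delta}$. The evaluation map sends $\U^G$ to the diagonal $X^n$. By \eqref{eqn_degree}, the part of \eqref{eqn_restrict} which has degree $k$ on $F$ is therefore a unit multiple of
\[ \rho'_*\big(\ev^*\gamma\cap[\U^G]^{\vir}\big)\otimes u^{(p-1)k/2}=q^*a\otimes u^{(p-1)k/2}. \]
The last equality is base change along $q$. Hence $\tilde a$ is a $p$th power of $a$.
\end{proof}

\begin{theorem} \label{thm_main}
Let $X$ be a smooth complex projective variety. Every Gromov-Witten class $\Omega_{1,n,\beta}(\gamma)$ of positive degree restricts to zero in $H^\bullet(\Mo_{1,n};\Q)$.
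\end{theorem}

\begin{proof}
The even cohomology of $\Mb_{1,n}$ is spanned by the classes of strata \cite{petersen}, so we may assume that the degree $k$ is odd. Spreading $X$ out and using deformation invariance, we may assume that it is defined over $\overline{\Q}$. We may also assume that $\gamma$ is integral. Put $d:=\dim X$ and $a:=a_\beta(\gamma)$.

Fix $S\subset\{2,\ldots,n\}$ with $k-1$ elements, and let $c\in H^1(\Gamma;P_{k-1}(\Q))$ be the symbol of $a|_{Y_S}$. By Lemma \ref{lem_detect} it suffices to show that $c=0$. Since $H^1(\Gamma;\Q)=0$, we may assume that $k\geq 3$. The class $c$ is parabolic by Proposition \ref{prop_bound}.

Let $p>d+k$ be a prime which satisfies the hypotheses of Theorem \ref{thm_power}. Suppose also that the finitely generated groups $H^1(\Gamma;P_{k-1}(\Z))$ and $H^1(\langle t\rangle;P_{k-1}(\Z))$ have no $p$-torsion. These conditions exclude only finitely many primes. The symbol over $\Zp$ is then identified with $c$, and it is parabolic.

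By Theorem \ref{thm_power} and Proposition \ref{prop_bound}, the class $a$ has a $p$th power of height at most $d$. Restrict it to the copy of $Y_{pk}$ where $x_{i,b}=x_{1,b}$ for all $i\notin S$ and all $b$. This inclusion is equivariant and compatible with $q$, and restriction does not increase the height. So $a|_{Y_S}$ also has a $p$th power of height at most $d$. By Theorem \ref{thm_raise}, the class $c$ is divisible by $p$ in $H^1(\Gamma;P_{k-1}(\Zp))$. As this holds for all but finitely many primes, $c=0$.
\end{proof}

\section{Applications} \label{sec_apps}

We now draw some consequences for the Deligne-Mumford compactification. Throughout this section $X$ is an arbitrary smooth complex projective variety.

\begin{cor} \label{cor_eleven} \
\begin{enumerate}
\item A genus one Gromov-Witten class of degree $k>0$ has no component of Hodge type $(k,0)$ or $(0,k)$.
\item In every genus, the Gromov-Witten classes of odd degree at most eleven vanish.
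\end{enumerate}
\end{cor}

\begin{proof}
A class which restricts to zero on $\Mo_{1,n}$ is a sum of pushforwards of classes of degree $k-2$ from the normalised boundary divisors. This gives (1). For (2), recall that $H^k(\Mb_{g,n};\Q)$ vanishes for odd $k\leq 9$ \cite{bfp}. The group $H^{11}(\Mb_{g,n};\Q)$ vanishes unless $g=1$, and in that case it has only the Hodge types $(11,0)$ and $(0,11)$ \cite{clp}.
\end{proof}

\begin{cor}
The classes $\Omega_{1,n,\beta}(\gamma)$ are tautological if $n\leq 11$ or if $\dim X\leq 10$.
\end{cor}

\begin{proof}
By \cite{petersen} we only need to show that the classes of odd degree vanish. The odd cohomology of $\Mb_{1,n}$ is zero for $n\leq 10$ and lies in degree eleven for $n=11$ \cite{getzler}, \cite{gpnon}. So the first case follows from Corollary \ref{cor_eleven}.

For the second case, we may assume that $X$ and the virtual class are defined over a number field. Each stratum of $\Mb_{1,n}$ is a finite quotient of a product of spaces $\Mo_{0,m}$ and at most one $\Mo_{1,m}$. The only Galois constituents of odd weight in the compactly supported cohomology of such a stratum are Tate twists of the $r_f$. By purity, these are the only constituents of the odd cohomology of $\Mb_{1,n}$. Every nonzero cusp form of level one has weight at least twelve, so Lemma \ref{lem_galois} shows that the odd classes vanish.
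\end{proof}

Graber and Pandharipande \cite{gpnon} showed that the locus in $\Mb_{2,20}$ of bielliptic curves with ten conjugate pairs of marked points has a non-tautological class. Van Zelm \cite{vz} proved the same for the bielliptic locus in $\Mb_{12}$.

\begin{cor}
Neither of these two algebraic classes lies in the ring generated by the tautological classes and the Gromov-Witten classes of all smooth projective varieties.
\end{cor}

\begin{proof}
It is shown in \cite{gpnon} and \cite{vz} that the pullback of each class under a gluing map from $\Mb_{1,11}\times\Mb_{1,11}$ has a nonzero component in $H^{11}\otimes H^{11}$. By the splitting axioms \cite{behrend}, the pullback of a Gromov-Witten class is a sum of external products of genus one Gromov-Witten classes. By the previous corollary it lies in the subring $H^{\mathrm{even}}\otimes H^{\mathrm{even}}$. The same is true of the pullback of a tautological class.
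\end{proof}

\begin{rem}
Theorem \ref{thm_main} does not follow from the algebraicity of the virtual class alone. If $X$ is a resolution of the coarse space of $\Mb_{1,11}$, then an algebraic correspondence from $X$ does produce the class of the discriminant. The additional property that we used is that passing to a cyclic cover multiplies the virtual dimension by exactly $p$.
\end{rem}

\begin{rem}
The odd classes supported on the boundary of $\Mb_{1,n}$ escape the argument because they involve $H^2(E)$, on which the isogeny defining $q$ acts as zero modulo $p$. For the constructions of Kontsevich and Hamilton, Theorem \ref{thm_raise} remains available, since it is purely topological. To exclude cusp forms there, one would need to construct $p$th powers from the $\ai$-structure and to find a replacement for Proposition \ref{prop_bound}. We leave both problems open.
\end{rem}

\end{document}
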